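# Quantum groups of Kac–Moody type: classification and rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the formal quasi-Hopf deformations of $U(\mathfrak g)$, in any number of parameters, for every infinite-dimensional Kac–Moody algebra $\mathfrak g$ with indecomposable Cartan matrix. Each is a twist of a unique Drinfeld–Jimbo algebra modified by explicit central terms, which vanish in corank at most one. If the matrix is not symmetrizable, only the central terms survive. If it is invertible, no form of coassociativity has to be assumed. The normal form extends to contragredient Lie superalgebras of corank at most one.

We also classify the deformations of the completed enveloping algebra, which extends Drinfeld's theorem from finite type to all Kac–Moody algebras. Finally, we determine when all quantizations of a multiparameter Lie bialgebra are formal multiparameter quantum groups.

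*2020 MSC:* 17B37, 17B62, 17B67.

## 1. Introduction

A quantized universal enveloping algebra (QUEA) is a formal Hopf deformation of an enveloping algebra. The basic example is the Drinfeld–Jimbo algebra $U_\hbar(\mathfrak g)$ of a symmetrizable Kac–Moody algebra. Versions with more parameters have been studied since Reshetikhin [Re]. García and Gavarini [GG] gathered them into one family, the *formal multiparameter QUEAs* (FoMpQUEAs). They proved that this family is stable under toral twists and toral 2-cocycles, and they identified its semiclassical limits, the *multiparameter Lie bialgebras* (MpLbA's). It is then natural to ask whether $U(\mathfrak g)$ has any deformation of an essentially different kind.

For finite-dimensional simple $\mathfrak g$, Drinfeld showed that the deformations form a one-parameter family up to twist [Dr2], [Dr3]; see [Ch] for a derived version. In infinite type, the results known to us prescribe additional structure.

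- Drinfeld [Dr1, §6] characterizes $U_\hbar(\mathfrak g)$ among quantizations of the standard cobracket that retain a Cartan subalgebra and a Cartan involution.
- Etingof and Kazhdan [EK] identify $U_\hbar(\mathfrak g)$ with the output of their quantization functor.
- Appel and Toledano Laredo [AT] prove uniqueness for structures given by universal formulas.
- Laugwitz [La] characterizes multiparameter quantum groups among pointed Hopf algebras with a triangular decomposition.

Frønsdal and Galindo [FG] and Frønsdal [Fr] found exceptional deformations at special multiparameters. Abedin and Maximov [AM] classified the classical twists of loop algebras. Fang [Fa] showed that a natural candidate for a non-symmetrizable quantum group does not specialize to $U(\mathfrak g)$.

The purpose of this paper is to answer the question with no additional structure assumed. We obtain the following results.

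1. Every deformation of $U(\mathfrak g)$, for $\mathfrak g$ an infinite-dimensional Kac–Moody algebra, is equivalent under twisting to exactly one member of an explicit list (Theorems 4.2.1 and 4.3.1). In corank at most one, which includes all affine and hyperbolic types, the list consists of the Drinfeld–Jimbo algebras if $\mathfrak g$ is symmetrizable, and of the trivial deformation otherwise.
2. The same theorems classify deformations of the completed enveloping algebra, where coproducts and twists may be infinite sums. The Drinfeld–Jimbo parameter is then replaced by that of a Drinfeld associator.
3. For an invertible Cartan matrix, any algebra map that deforms the coproduct is conjugate to a standard coproduct (Theorem 4.4.1).
4. In infinite type and corank at most one, all quantizations of a MpLbA on $\mathfrak g$ are FoMpQUEAs exactly when an explicit non-resonance condition holds (Theorem 5.1.3).

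The normal form in (1) also holds for infinite-dimensional contragredient Lie superalgebras of corank at most one. There the matrix itself may vary, and we do not determine which variations are flat.

We follow Drinfeld's order-by-order method, for which we need a substitute for Whitehead's lemmas. We cut a cocycle into layers according to the height of its first tensor factor, and remove one layer at a time. For finite tensors the process runs inwards, and works because $\mathfrak g$ is infinite-dimensional. For infinite tensors it runs outwards. The recursion is akin to those that produce the $R$-matrix in [Lu, §4.1] and [Fr]. It uses no presentation of $\mathfrak g$ beyond the Chevalley relations.

Section 2 introduces the standard deformations. Section 3 contains the computations with cocycles, and Section 4 the classification. Section 5 applies it to multiparameter quantum groups.

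## 2. Contragredient algebras and their deformations

Throughout, $\Bbbk$ is a field of characteristic zero. The Koszul sign rule is in force, and all structure maps, lifts and cocycles preserve parity.

### 2.1. Cartan data and completions

**2.1.1. Contragredient algebras.** Let $A=(a_{ij})$ be a non-zero $n\times n$ matrix over $\Bbbk$. We assume that $a_{ij}=0$ if and only if $a_{ji}=0$, and that the graph of $A$ is connected. Fix a realization $(\mathfrak h,\{\alpha_i\},\{h_i\})$ as in [Ka, §1.1], so that $\alpha_j(h_i)=a_{ij}$. Put
$$\mathfrak h'=\sum_i\Bbbk h_i,\qquad \mathfrak z=\bigcap_i\operatorname{Ker}\alpha_i\subseteq\mathfrak h'.$$
Then $\dim\mathfrak z=\dim\mathfrak h/\mathfrak h'=\operatorname{cork}A$, and $h_i\notin\mathfrak z$.

Give each pair of symbols $e_i,f_i$ a common parity, and put $\kappa_{ij}=(-1)^{|e_i||e_j|}$. Let $\mathfrak f$ be the free Lie superalgebra on $V=\mathfrak h\oplus\bigoplus_i(\Bbbk e_i\oplus\Bbbk f_i)$. The *Chevalley relators* are, for $x,y\in\mathfrak h$,
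$$[x,y],\qquad [x,e_i]-\alpha_i(x)e_i,\qquad [x,f_i]+\alpha_i(x)f_i,\tag{R1}$$
$$r_{ij}=[e_i,f_j]-\delta_{ij}h_i.\tag{R2}$$
They define an algebra $\tilde{\mathfrak g}$. Its largest ideal meeting $\mathfrak h$ trivially is a sum $\mathfrak r_+\oplus\mathfrak r_-$ of ideals with positive and negative weights. The quotient is $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$. We write $\mathfrak g=\bigoplus_m\mathfrak g_m$ for the grading by height, $\mathfrak b_\pm=\mathfrak h\oplus\mathfrak n_\pm$, and $U=U(\mathfrak g)$ with coproduct $\Delta_0$.

The *Kac–Moody case* is the case where $A$ is a generalized Cartan matrix and all generators are even.

**Lemma 2.1.2.** *(a) For $m\ge1$, the maps $\operatorname{ad}f_j$ are jointly injective on $\mathfrak g_m$, and the maps $\operatorname{ad}e_i$ are jointly injective on $\mathfrak g_{-m}$.*

*(b) If $\dim\mathfrak g=\infty$, both families are jointly injective on every $\mathfrak g_m$ with $m\ne0$.*

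*Proof.* By the Chevalley symmetry it suffices to consider a weight vector $0\ne u\in\mathfrak g_m$ with $m\geq1$.

(a) If all $f_j$ kill $u$, it generates an ideal contained in $\mathfrak n_+$, which is impossible.

(b) If all $e_i$ kill $u$, it generates an ideal with heights at most $m$. By (a) this ideal contains some $e_i$. It then contains $h_i$, and every $e_j$ with $a_{ij}\ne0$. By connectedness it contains $\mathfrak n_+$, so $\dim\mathfrak g<\infty$. ∎

**2.1.3. The two settings.** We treat two problems in parallel.

In the *ordinary setting* we assume that $\dim\mathfrak g=\infty$, and that either we are in the Kac–Moody case or $\operatorname{cork}A\le1$. We put $\mathsf U^p=U^{\otimes p}$ and $\mathsf L^p=\Lambda^p\mathfrak g$, viewed as the space of alternating tensors. Thus $u\wedge v=\frac12(u\otimes v-v\otimes u)$ for even $u,v$.

In the *completed setting* we assume that we are in the Kac–Moody case, of any type. Grade $U^{\otimes p}=U(\mathfrak b_-)^{\otimes p}\otimes U(\mathfrak n_+)^{\otimes p}$ by the height of the second factor. Let $\mathsf U^p$ be the product of the graded pieces, and $\mathsf L^p$ the closure of $\Lambda^p\mathfrak g$. The algebra $\widehat U=\mathsf U^1$ is a completion of the kind considered in [Dr4, §8]. Its discrete modules are those in which each vector is killed by all sufficiently long monomials in the $e_i$.

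Let $\partial:\mathsf U^p\to\mathsf U^{p+1}$ be the cobar differential; for instance $\partial u=1\otimes u-\Delta_0u+u\otimes1$. By [Dr2, Proposition 2.2],
$$\operatorname{Ker}(\partial|_{\mathsf U^p})=\mathsf L^p\oplus\partial\mathsf U^{p-1},\qquad \operatorname{Alt}\circ\,\partial=0.\tag{2.1}$$
This is a statement about symmetric coalgebras, and holds equally for superspaces. It passes to the completion because $\partial$ preserves the grading above.

All these spaces are products of $\mathfrak h$-diagonalizable modules. Hence a cocycle of the abelian Lie algebra $\mathfrak h$ with no component of weight zero is a coboundary.

### 2.2. Deformations and twists

Let $R$ be a complete Noetherian local $\Bbbk$-algebra with maximal ideal $\mathfrak m$ and residue field $\Bbbk$, such as $\Bbbk[[t_1,\dots,t_l]]$. We give the definitions for Artinian $R$; in general one takes inverse limits.

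**Definition 2.2.1.** A *deformation* is a triple $(\mathcal H,\Delta,\Phi)$ reducing to $(\mathsf U^1,\Delta_0,1)$ modulo $\mathfrak m$. Here $\mathcal H$ is the module $R\otimes\mathsf U^1$ with a unital associative product, $\Delta:\mathcal H\to\mathcal H^{\otimes2}$ is an algebra map, and $\Phi\in\mathcal H^{\otimes3}$ satisfies
$$(\mathrm{id}\otimes\Delta)\Delta(u)=\Phi\,(\Delta\otimes\mathrm{id})\Delta(u)\,\Phi^{-1}\tag{2.2}$$
and the pentagon identity
$$(\mathrm{id}\otimes\mathrm{id}\otimes\Delta)(\Phi)\,(\Delta\otimes\mathrm{id}\otimes\mathrm{id})(\Phi)=(1\otimes\Phi)\,(\mathrm{id}\otimes\Delta\otimes\mathrm{id})(\Phi)\,(\Phi\otimes1).$$
In the completed setting, all maps are continuous, $\mathcal H$ has a basis of open left ideals, and $\mathcal H^{\otimes p}$ means the completed tensor power $R\otimes\mathsf U^p$.

For $J\in1+\mathfrak m\mathcal H^{\otimes2}$, the *twist* $\mathcal H^J$ has the same product, and
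$$\Delta^J=J\Delta J^{-1},\qquad \Phi^J=(1\otimes J)\,(\mathrm{id}\otimes\Delta)(J)\,\Phi\,(\Delta\otimes\mathrm{id})(J^{-1})\,(J^{-1}\otimes1).$$
An *equivalence* $\mathcal H\to\mathcal H'$ is a pair $(J,\sigma)$, where $\sigma:\mathcal H^J\to\mathcal H'$ is an isomorphism equal to the identity modulo $\mathfrak m$.

We require neither a counit nor an antipode, so all Hopf and quasi-Hopf deformations are included.

### 2.3. Standard deformations

Put
$$Z=\operatorname{Hom}\big(\Lambda^2(\mathfrak h/\mathfrak h'),\mathfrak z\big)\oplus\operatorname{Hom}\big(\mathfrak h/\mathfrak h',\Lambda^2\mathfrak z\big)\oplus\Lambda^3\mathfrak z .$$
This space is zero exactly when $\operatorname{cork}A\le1$.

**Definition 2.3.1.** A *datum* consists of an element $\zeta=(\omega,B,\varphi)\in\mathfrak m\otimes Z$, lifts $H_i\in R\otimes\mathfrak h$ of the $h_i$, and elements $c_i\in\mathfrak m$ with
$$c_i\,\alpha_j(H_i)=c_j\,\alpha_i(H_j).\tag{2.3}$$
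In the Kac–Moody case we require $H_i=h_i$.

*Standard generators* of a deformation are lifts $E_i,F_i$ of $e_i,f_i$, together with a linear lift of $\mathfrak h$ that we omit from the notation, such that
$$[x,y]=\omega(x,y),\quad [x,E_i]=\alpha_i(x)E_i,\quad [x,F_i]=-\alpha_i(x)F_i,\quad [E_i,F_j]=\delta_{ij}\frac{\sinh(c_iH_i)}{c_i}\tag{2.4}$$
and, with $K_i=\exp(c_iH_i/2)$,
$$\begin{gathered}\Delta x=x\otimes1+1\otimes x+B(x),\\ \Delta E_i=E_i\otimes K_i^{-1}+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+K_i\otimes F_i .\end{gathered}\tag{2.5}$$
The fraction stands for the series $H_i+c_i^2H_i^3/6+\cdots$. An ordinary deformation is *standard* if it has standard generators and $\Phi=\exp\varphi$.

Let $\mathcal F=R\otimes T(V)$ be the free algebra. Formulas (2.5) define a coassociative coproduct $\Delta_{\mathcal F}$ on it, whether or not (2.3) holds.

**2.3.2. The models $M(c,\zeta)$.** In the Kac–Moody case every datum occurs. If $A$ is symmetrizable, fix $d_i>0$ with $d_ia_{ij}=d_ja_{ji}$. Then (2.3) means that $c_i=c\,d_i$ for some $c\in\mathfrak m$. If $A$ is not symmetrizable, (2.3) forces all $c_i$ to vanish, and we put $c=0$.

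The algebra $U_\hbar(\mathfrak g)$ is a flat deformation of $U$ with a triangular decomposition [EK, Theorem 3.7], [GG, Theorems 4.2.9 and 6.1.4]. Multiplying its usual generators by toral units and substituting $\hbar\mapsto c$ gives (2.4) and (2.5) with $\zeta=0$. The subalgebra generated by $\mathfrak h'$ and the $E_i,F_i$ is a flat deformation of $U([\mathfrak g,\mathfrak g])$. For $c=0$, use $R\otimes U([\mathfrak g,\mathfrak g])$ instead.

Adjoin to this algebra a basis of a complement of $\mathfrak h'$ in $\mathfrak h$, by successive Ore extensions prescribed by (2.4). The required derivations exist because $\omega$ has central values. Formulas (2.5) respect the new relations because $B$ has central values. The element $\exp\varphi$ is central, and satisfies the pentagon because $\mathfrak z$ consists of primitive elements. We obtain a standard deformation $M(c,\zeta)$.

**2.3.3. The models $\widehat M(s,\zeta)$.** The algebra $M(0,\zeta)$ is the enveloping algebra of $R\otimes\mathfrak g$ with bracket $[\ ,\ ]+\omega$. Its completion is denoted $\widehat M(0,\zeta)$.

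Suppose $A$ is symmetrizable, and let $\Omega$ be the Casimir tensor of the invariant form. By [Dr3, §5] there is an even rational Lie associator $\Psi(X,Y)=\exp(\frac1{24}[X,Y]+\cdots)$. For $s\in\mathfrak m$, define $\widehat M(s,\zeta)$ by replacing the associator of $\widehat M(0,\zeta)$ with
$$\Psi(\sqrt s\,\Omega_{12},\sqrt s\,\Omega_{23})\,\exp\varphi .$$
For $\zeta=0$ this is Drinfeld's construction. In general, the elements
$$[\Delta u,\Omega]\ \ (u\in\mathfrak g),\qquad(\Delta\otimes\mathrm{id})\Omega-\Omega_{13}-\Omega_{23},\qquad[\Omega_{12},\Omega_{13}+\Omega_{23}]$$
are tensors in $\mathfrak z$, so they disappear inside any further commutator. The quadratic part of the pentagon uses only $[\Omega_{12},\Omega_{34}]=[\Omega_{13},\Omega_{24}]=0$. Hence the axioms still hold. If $A$ is not symmetrizable, we allow only $s=0$.

## 3. Cocycles and invariants

### 3.1. Layers of a cocycle

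Let $M$ be $\mathsf L^p$ or a submodule of $\mathfrak g^{\otimes p}$. By a *cocycle* we mean a 1-cocycle $\theta:\mathfrak f\to M$. It is freely determined by its values on $V$. The coboundary of $y\in M$ is $\mathsf dy:u\mapsto u\cdot y$. We call $\theta$ *homogeneous* if $\theta(\mathfrak h)\subseteq M^{\mathfrak g}$ and $\theta(e_i),\theta(f_i)$ have weights $\alpha_i,-\alpha_i$.

**Lemma 3.1.1.** *A cocycle that kills* (R1) *is cohomologous to a homogeneous one.*

*Proof.* After subtracting a coboundary, $\theta(\mathfrak h)$ has weight zero. In the identity $(x-\alpha_i(x))\cdot\theta(e_i)=e_i\cdot\theta(x)$, the right side has weight $\alpha_i$, while the left side has no component of that weight. So both vanish. The same applies to $f_i$. ∎

**3.1.2. Layers.** Let $N$ be a tensor power of $\mathfrak g$. For $y$ in $\mathfrak g\otimes N$, or in its completion, let $y_m$ be the component in $\mathfrak g_m\otimes N$. Write $u^{(1)},u^{(2)}$ for the actions of $u\in\mathfrak g$ on the two factors.

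The *layer* $m$ of a homogeneous cocycle is the family of all $\theta(e_i)_m$ and $\theta(f_j)_{m-1}$. For $W_{ij}=\theta([e_i,f_j])$ we have
$$(W_{ij})_{m-1}=\Big(e_i^{(2)}\theta(f_j)_{m-1}-\kappa_{ij}f_j^{(1)}\theta(e_i)_m\Big)+\Big(e_i^{(1)}\theta(f_j)_{m-2}-\kappa_{ij}f_j^{(2)}\theta(e_i)_{m-1}\Big).\tag{3.1}$$
The first bracket involves only layer $m$, and the second only layer $m-1$. If $y\in\mathfrak g_m\otimes N$ has weight zero, then $\mathsf dy$ lives in layers $m$ and $m+1$. For $N=\mathfrak g$, the flip exchanges layers $m$ and $1-m$.

**Lemma 3.1.3.** *Let $\theta$ be homogeneous, with layer $m-1$ equal to zero and $(W_{ij})_{m-1}=0$ for all $i,j$. Suppose that the $f_j$ are jointly injective on $\mathfrak g_m$, and the $e_i$ on $N_{-m}$. Then layer $m$ of $\theta-\mathsf dy$ vanishes for some $y\in\mathfrak g_m\otimes N_{-m}$ of weight zero.*

*Proof.* Put $P_i=\theta(e_i)_m$ and $Q_j=\theta(f_j)_{m-1}$. By (3.1), $e_i^{(2)}Q_j=\kappa_{ij}f_j^{(1)}P_i$. Choose maps $\ell_j:\mathfrak g_{m-1}\to\mathfrak g_m$ of weight $\alpha_j$ with $\sum_j\ell_j\operatorname{ad}f_j=\mathrm{id}$, and set $y=\sum_j\ell_j^{(1)}Q_j$. Then
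$$e_i^{(2)}y=\sum_j\ell_j^{(1)}f_j^{(1)}P_i=P_i .$$
It follows that $e_i^{(2)}(Q_j-f_j^{(1)}y)=0$ for all $i$. Hence $Q_j=f_j^{(1)}y$. ∎

**3.1.4. The local part.** Let $\theta$ be homogeneous with values in $\mathsf L^2$. Its layers $0$ and $1$ have the form
$$e_i\mapsto T_i\wedge e_i,\qquad f_i\mapsto T_i'\wedge f_i\qquad(T_i,T'_i\in\mathfrak h).$$
We call this the *local part* of $\theta$. Its contribution to $W_{ij}$ is
$$\big(\alpha_j(T_i)-\alpha_i(T_j')\big)\,e_i\wedge f_j+\delta_{ij}(T_i+T_i')\wedge h_i .\tag{3.2}$$

Write $\iota_i$ for contraction of the first factor with $\alpha_i$. For $y\in\Lambda^2\mathfrak h$, the cocycle $\mathsf dy$ equals its local part, with $T_i=-T_i'=2\iota_iy$. The $\alpha_i$ are independent, so these *toral coboundaries* are exactly the local parts with
$$T_i'=-T_i,\qquad\alpha_j(T_i)+\alpha_i(T_j)=0.\tag{3.3}$$
In the Kac–Moody case, the local part of $\mathsf d(e_k\wedge f_k)$ is
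$$T_i=T_i'=-\delta_{ik}h_i.\tag{3.4}$$

### 3.2. Invariants

**Lemma 3.2.1.** *In the ordinary setting, $(\mathfrak g^{\otimes p})^{\mathfrak g}=\mathfrak z^{\otimes p}$. Moreover, if $y\in\Lambda^2\mathfrak g$ has weight zero and $\mathsf dy$ equals its local part, then $y\in\Lambda^2\mathfrak h$.*

*Proof.* The highest component $y_m$ of an invariant is killed by all $e_i^{(1)}$, and the lowest by all $f_j^{(1)}$. By Lemma 2.1.2(b), the first factor lies in $\mathfrak h$, and hence in $\mathfrak z$. The same holds for each factor.

For the second claim, a lowest component $y_m$ with $m\le-1$ would give a non-zero layer $m$ in $\mathsf dy$. Skew-symmetry then excludes $m\geq1$. ∎

**Lemma 3.2.2.** *In the completed setting, $(\mathsf L^2)^{\mathfrak g}=\Lambda^2\mathfrak z$. The space $(\mathsf L^3)^{\mathfrak g}$ is $\Lambda^3\mathfrak z\oplus\Bbbk[\Omega_{12},\Omega_{23}]$ if $A$ is symmetrizable, and $\Lambda^3\mathfrak z$ otherwise.*

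*Proof.* Let $y\in\mathsf L^2$ be invariant. The local part of $\mathsf dy$ vanishes, so §3.1.4 gives $y_{\pm1}=0$ and $y_0\in\Lambda^2\mathfrak z$. The identities $f_j^{(1)}y_m=-f_j^{(2)}y_{m-1}$ then give $y_m=0$ for all $m\geq1$. Thus $y=y_0$.

Let $\psi\in\mathsf L^3$ be invariant. Call $\max|m_k|$ the *size* of its component of heights $(m_1,m_2,m_3)$. Up to order and a common sign, a triple of size $m$ is $(-a,-b,m)$ with $a,b\ge0$ and $a+b=m$.

Suppose that $m\ge2$ and that all components of smaller size vanish. If $a,b\ge1$, the component $(-a,-b,m-1)$ of $f_j\cdot\psi=0$ shows that $f_j$ kills the third factor of the component $(-a,-b,m)$ of $\psi$. This component therefore vanishes, by Lemma 2.1.2(a). The component $(0,1-m,m)$ of $e_i\cdot\psi=0$ now shows in the same way that the component $(0,-m,m)$ vanishes. The opposite signs are symmetric. So $\psi$ is determined by its part of size at most one,
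$$\psi_0+\sum_iS_i\wedge e_i\wedge f_i,\qquad\psi_0\in\Lambda^3\mathfrak h,\quad S_i\in\mathfrak h .$$

The component of $e_i\cdot\psi$ in $\Lambda^2\mathfrak h\wedge e_i$ shows that $\iota_i\psi_0$ is a non-zero constant times $S_i\wedge h_i$. Applying $\iota_i$ again gives $S_i=\gamma_ih_i$ for a scalar $\gamma_i$. Hence $\psi_0\in\Lambda^3\mathfrak z$.

For $i\ne j$ with $a_{ij}\ne0$, let $u$ be the coefficient of $[e_i,e_j]\wedge f_i\wedge f_j$ in $\psi$. The coefficients of $e_j\wedge f_i\wedge f_j$ in $f_i\cdot\psi$ and of $e_i\wedge f_i\wedge f_j$ in $f_j\cdot\psi$ give
$$u\,a_{ij}=-\gamma_ja_{ji},\qquad u\,a_{ji}=-\gamma_ia_{ij}.$$
Therefore $\gamma_ia_{ij}^2=\gamma_ja_{ji}^2$, and $\gamma_1$ determines all the $\gamma_i$. If $\gamma_1\ne0$, the ratios $\gamma_i/\gamma_1$ are squares of positive rationals, and these rationals symmetrize $A$. Conversely, for symmetrizable $A$ the invariant $[\Omega_{12},\Omega_{23}]$ does not lie in $\Lambda^3\mathfrak z$. ∎

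### 3.3. Normal forms

The matrix $\eta$ in the next statement will measure the failure of (2.3).

**Proposition 3.3.1.** *In the ordinary setting, let $\theta:\mathfrak f\to\Lambda^2\mathfrak g$ be a cocycle that kills* (R1). *Suppose $\theta(r_{ij})=-\eta_{ij}\,e_i\wedge f_j$ for a skew-symmetric matrix $\eta$. Then, after subtracting a coboundary,*
$$\theta(e_i)=\gamma_ih_i\wedge e_i,\qquad\theta(f_i)=\gamma_ih_i\wedge f_i,\qquad\theta|_{\mathfrak h}\in\operatorname{Hom}(\mathfrak h/\mathfrak h',\Lambda^2\mathfrak z),$$
*where $\gamma_ia_{ij}-\gamma_ja_{ji}=-\eta_{ij}$.*

*Proof.* We may assume that $\theta$ is homogeneous, so $\theta(\mathfrak h)\subseteq\Lambda^2\mathfrak z$. Then $W_{ij}=\delta_{ij}\theta(h_i)-\eta_{ij}e_i\wedge f_j$, and $(W_{ij})_l=0$ for $|l|\ge2$.

Suppose the lowest non-zero layer is $m\le-1$. Lemma 3.1.3 applies, by Lemma 2.1.2(b), and provides an element $y$. Subtract $\mathsf d(y-y^{21})$. Since $\mathsf dy^{21}$ lives in the positive layers $-m$ and $1-m$, this raises the lowest layer. After finitely many steps the negative layers vanish. By skew-symmetry, $\theta$ then equals its local part on the $e_i,f_i$.

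By (3.2), $(T_i+T_i')\wedge h_i=\theta(h_i)\in\Lambda^2\mathfrak z$. Both sides vanish because $h_i\notin\mathfrak z$. So we can write $T_i=\gamma_ih_i+S_i$ and $T_i'=\gamma_ih_i-S_i$. The rest of (3.2) reads
$$(\gamma_ia_{ij}-\gamma_ja_{ji})+\big(\alpha_j(S_i)+\alpha_i(S_j)\big)=-\eta_{ij}.$$
The second bracket is the symmetric part of this identity, so it vanishes. By (3.3), a toral coboundary removes the $S_i$. ∎

**Proposition 3.3.2.** *In the completed setting, let $\theta:\mathfrak f\to\mathsf L^2$ be a cocycle that kills* (R1) *and* (R2). *Then, after subtracting a coboundary, $\theta(e_i)=\theta(f_i)=0$ and $\theta|_{\mathfrak h}\in\operatorname{Hom}(\mathfrak h/\mathfrak h',\Lambda^2\mathfrak z)$.*

*Proof.* Assume that $\theta$ is homogeneous. The component $(W_{ii})_0$ involves only the local part. As above, it gives $\theta(h_i)=0$ and $T_i+T_i'\in\Bbbk h_i$. Thus all $W_{ij}$ vanish, and by (3.4) we may assume $T_i'=-T_i$.

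Put $\mu_{ij}=\frac12(\alpha_j(T_i)+\alpha_i(T_j))$. The equation $(W_{ij})_1=0$ is
$$\mu_{ij}\,e_i\otimes f_j+e_i^{(2)}\theta(f_j)_1-f_j^{(1)}\theta(e_i)_2=0.$$
If $\alpha_i+\alpha_j$ is not a root, its component along $e_i\otimes f_j$ gives $\mu_{ij}=0$.

Otherwise put $e=[e_i,e_j]$ and $f=[f_i,f_j]$. Let $u_i,u_j,v_i,v_j$ be the coefficients of
$$e\otimes f_j\text{ in }\theta(e_i),\qquad e\otimes f_i\text{ in }\theta(e_j),\qquad e_j\otimes f\text{ in }\theta(f_i),\qquad e_i\otimes f\text{ in }\theta(f_j).$$
The coefficients of $e_j\otimes f_j$ in $W_{ii}$ and of $e_i\otimes f_i$ in $W_{jj}$ give $u_i=v_i$ and $u_j=v_j$. Those of $e_i\otimes f_j$ in $W_{ij}$ and of $e_j\otimes f_i$ in $W_{ji}$ give
$$\mu_{ij}=a_{ij}v_j+a_{ji}u_i,\qquad\mu_{ij}=-a_{ji}v_i-a_{ij}u_j .$$
So again $\mu_{ij}=0$. By (3.3), a toral coboundary removes layers $0$ and $1$.

Now apply Lemma 3.1.3 for $m=2,3,\dots$, using Lemma 2.1.2(a), and subtract $\mathsf d(y-y^{21})$ each time. The sum of the elements $y-y^{21}$ converges in $\mathsf L^2$. In the limit all non-negative layers vanish, and by skew-symmetry so do the others. ∎

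**Lemma 3.3.3.** *In either setting, a cocycle $\theta:\mathfrak f\to\mathsf L^1$ that kills* (R1) *and* (R2) *is cohomologous to one with $\theta(e_i)=\theta(f_i)=0$ and $\theta|_{\mathfrak h}\in\operatorname{Hom}(\mathfrak h/\mathfrak h',\mathfrak z)$.*

*Proof.* A homogeneous $\theta$ satisfies $\theta(\mathfrak h)\subseteq\mathfrak z$, $\theta(e_i)=\lambda_ie_i$ and $\theta(f_i)=\lambda_i'f_i$. Then $\theta(h_i)=(\lambda_i+\lambda_i')h_i$ lies in $\mathfrak z$, so it is zero. Subtract $\mathsf dx$, where $\alpha_i(x)=-\lambda_i$. ∎

## 4. Classification of the deformations

### 4.1. Small extensions

Let $R$ be Artinian, and let $0\ne\varepsilon\in\mathfrak m$ satisfy $\varepsilon\mathfrak m=0$. For a deformation $\mathcal H$ we identify $\varepsilon\mathcal H^{\otimes p}$ with $\varepsilon\mathsf U^p$. We shall often use the following remark.

$(\ast)$ *A congruence modulo $\varepsilon$ becomes an equality after multiplication by an element of $\mathfrak m$.*

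Let $\mathfrak k$ be the kernel of $\mathfrak f\to\mathfrak g$.

**Lemma 4.1.1.** *Let $\mathcal H'$ be an uncompleted deformation with standard generators. Let $\mathcal H$ be a deformation, in either setting, with lifts of the generators that satisfy (2.5) for the same datum. Let $\pi':\mathcal F\to\mathcal H'$ and $\pi:\mathcal F\to\mathcal H$ be the induced maps. Put $\mathcal I=\operatorname{Ker}\pi'$, and assume $\pi(\mathcal I)\subseteq\varepsilon\mathcal H$.*

*Then there is an $\mathfrak f$-equivariant map $\lambda:\mathfrak k\to\mathsf L^1$ such that $\pi(\tilde v)=\varepsilon\lambda(v)$ whenever $\tilde v\in\mathcal I$ lifts $v\in\mathfrak k$. If (2.4) also holds in $\mathcal H$, then $\pi(\mathcal I)=0$.*

*Proof.* The map $\pi'$ is onto and $\mathcal H'$ is free over $R$. So $\mathcal I/\mathfrak m\mathcal I$ is the kernel of $T(V)\to U$, which is the ideal generated by $\mathfrak k$. Since $\pi(\mathfrak m\mathcal I)=0$, we obtain a $T(V)$-bimodule map $\lambda$ from this ideal to $\mathsf U^1$.

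Let $\mathcal J=\mathcal I\otimes\mathcal F+\mathcal F\otimes\mathcal I$. For $v\in\mathfrak k$, the element $\Delta_{\mathcal F}\tilde v-\tilde v\otimes1-1\otimes\tilde v$ lies in $\mathcal J\cap\mathfrak m\mathcal F^{\otimes2}$. By freeness this intersection is $\mathfrak m\mathcal J$, which $\pi\otimes\pi$ kills. Hence $\lambda(v)$ is primitive, that is, $\lambda(v)\in\mathsf L^1$.

If (2.4) holds in $\mathcal H$, then $\lambda$ kills the Chevalley relators and descends to $\mathfrak r_+\oplus\mathfrak r_-$. The image of $\mathfrak r_\pm$ is an ideal of $\mathfrak g$ contained in $\mathfrak n_\pm$, so it is zero. ∎

**Corollary 4.1.2.** *An ordinary standard deformation is determined by its datum. A completed deformation that has standard generators with $c=0$ is isomorphic to $\widehat M(0,\zeta)$ as a topological algebra with coproduct.*

*Proof.* By induction on the length of $R$, the lemma gives a map $\mathcal H'\to\mathcal H$ that matches the generators. In the ordinary setting it is bijective, being the identity modulo $\mathfrak m$.

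In the completed setting, take $\mathcal H'=M(0,\zeta)$. Let $Y$ be the quotient of $\mathcal H$ by an open left ideal. Each $\mathfrak m^lY/\mathfrak m^{l+1}Y$ is a discrete $\widehat U$-module. There are finitely many monomials in the $E_i$ of each length, so all sufficiently long ones kill $1\in Y$. Thus the map is continuous and extends to $\widehat M(0,\zeta)$. The extension is the identity modulo the nilpotent ideal $\mathfrak m$, so it has a continuous inverse. ∎

### 4.2. Reduction to standard form

**Theorem 4.2.1.** *Let $R$ be a complete Noetherian local $\Bbbk$-algebra with residue field $\Bbbk$.*

*(a) Let $\mathfrak g$ be infinite-dimensional, and either a Kac–Moody algebra or a contragredient Lie superalgebra with $\operatorname{cork}A\le1$. Then every deformation of $U(\mathfrak g)$ over $R$ is equivalent to a standard one.*

*(b) Let $\mathfrak g$ be any Kac–Moody algebra as in §2.1.1. Then every deformation of $\widehat U$ over $R$ is equivalent to some $\widehat M(s,\zeta)$.*

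*Proof.* The ring $R$ is the limit of a tower of extensions as in §4.1, and twists lift along surjections. So it suffices to prove the following. If $\mathcal H/\varepsilon\mathcal H$ has the asserted form, then so does a twist of $\mathcal H$ by some $J\equiv1\pmod\varepsilon$, with generators and parameters lifting the given ones.

Lift the generators and parameters arbitrarily, keeping $H_i=h_i$ in the Kac–Moody case and $c_i=0$ in (b). Then
$$c_i\alpha_j(H_i)-c_j\alpha_i(H_j)=\varepsilon\eta_{ij}$$
for a skew-symmetric matrix $\eta$ over $\Bbbk$. For a generator $X\in V$, write
$$\Delta(X)=\Delta_{\mathcal F}(X)+\varepsilon\theta(X),\qquad\theta(X)\in\mathsf U^2,$$
where $\Delta_{\mathcal F}(X)$ is evaluated in $\mathcal H^{\otimes 2}$.

We have two ways to modify these choices. Twisting by $1+\varepsilon y$ adds $\varepsilon\,\partial y$ to $\Phi$ and subtracts $\mathsf dy$ from $\theta$. Adding $\varepsilon u$ to the lift of $X$ subtracts $\partial u$ from $\theta(X)$.

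*Step 1: the associator.* Let $\Phi_0$ be the associator prescribed by the lifted parameters. The element $\Phi_0-1$ has coefficients in $\mathfrak m$. By $(\ast)$, $\Phi_0$ is well defined in $\mathcal H^{\otimes3}$, satisfies the pentagon, and commutes with the image of $(\Delta\otimes\mathrm{id})\Delta$.

Write $\Phi=\Phi_0+\varepsilon\psi$. The pentagon gives $\partial\psi=0$. By (2.1), a twist makes $\psi$ alternating. Since $\Delta_{\mathcal F}$ is coassociative, (2.2) reduces to
$$\partial\theta(X)=-X\cdot\psi .$$
Applying $\operatorname{Alt}$ shows that both sides vanish. Thus $\psi$ is invariant. By Lemma 3.2.1 or 3.2.2, it is absorbed by changing the lifts of $\varphi$ and $s$. By (2.1) again, we can change the lifts of the generators so that $\theta(V)\subseteq\mathsf L^2$. Extend $\theta$ to a cocycle $\mathfrak f\to\mathsf L^2$.

*Step 2: the errors in the relations.* For a Chevalley relator $r$, let $\varepsilon\rho(r)$ be the left side minus the right side of the corresponding relation (2.4). We apply $\Delta$ to this element.

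By $(\ast)$, the $K_i$ commute with the generators exactly as (2.4) predicts, and the values of $B$ are central. We also have the identity
$$\sinh(a+b)=\sinh(a)\,e^{-b}+e^a\sinh(b).$$
Consequently $\Delta_{\mathcal F}$ produces $\varepsilon(\rho(r)\otimes1+1\otimes\rho(r))$, together with one cross term when $r=r_{ij}$:
$$[E_i\otimes K_i^{-1},K_j\otimes F_j]+[K_i\otimes E_i,F_j\otimes K_j^{-1}].$$
This cross term equals
$$(1-e^{-\varepsilon\eta_{ij}/2})\,e_i\otimes f_j+\kappa_{ij}(1-e^{\varepsilon\eta_{ij}/2})\,f_j\otimes e_i=\varepsilon\eta_{ij}\,e_i\wedge f_j .$$
The difference between $\Delta$ and $\Delta_{\mathcal F}$ contributes $\varepsilon\theta(r)$. Hence
$$-\partial\rho(r)=\theta(r)\ \text{ for $r$ in (R1)},\qquad-\partial\rho(r_{ij})=\theta(r_{ij})+\eta_{ij}\,e_i\wedge f_j.\tag{4.1}$$
The left sides are symmetric and the right sides are skew-symmetric, so all of them vanish. In particular $\rho(r)\in\mathsf L^1$.

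*Step 3: the coproduct.* By Step 2, Proposition 3.3.1 or 3.3.2 applies to $\theta$. We remove the coboundary by a twist $1+\varepsilon y$ with $y\in\mathsf L^2$, which does not change $\Phi$.

Replace $B$ by $B+\varepsilon\theta|_{\mathfrak h}$. In case (a), also replace $c_i$ by $c_i+\varepsilon\gamma_i$. This adds $\varepsilon\gamma_ih_i\wedge e_i$ to $\Delta_{\mathcal F}(E_i)$, acts likewise on $F_i$, and leaves (2.4) unchanged. Now (2.3) and (2.5) hold exactly. They continue to hold if the generators are changed by elements of $\varepsilon\mathsf L^1$.

*Step 4: the product.* Write $\rho(x,y)$, $\rho_i(x)$ and $\rho_{ij}$ for the errors in the relations for $[x,y]$, $[x,E_i]$ and $[E_i,F_j]$. By $(\ast)$, the values of $\omega$ are central.

The Jacobi identity shows that $\rho(x,y)$ is a 2-cocycle of $\mathfrak h$. After changing the lift of $\mathfrak h$, we may assume $\rho(x,y)\in\mathfrak h$. The Jacobi identity for $x,y,E_i$ then reads
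$$(\operatorname{ad}x-\alpha_i(x))\rho_i(y)-(\operatorname{ad}y-\alpha_i(y))\rho_i(x)=\alpha_i(\rho(x,y))\,e_i .$$
Both sides vanish for reasons of weight. So $\rho(x,y)\in\mathfrak z$, and after changing $E_i$ we have $\rho_i(x)\in\Bbbk e_i$. Treat $F_i$ in the same way.

The $\alpha_i$ are independent, so changing the lift of $\mathfrak h$ by a map into $\varepsilon\mathfrak h$ makes all $\rho_i$ zero. There remain linear forms $b_i$ with
$$[x,F_i]=-\alpha_i(x)F_i-\varepsilon b_i(x)f_i .$$
Applying $\operatorname{ad}x$ to the relation for $[E_i,F_j]$ gives
$$\big(\operatorname{ad}x-(\alpha_i-\alpha_j)(x)\big)\rho_{ij}=-\delta_{ij}\big(b_i(x)h_i+\rho(x,h_i)\big).$$
Again both sides vanish. Since $h_i\notin\mathfrak z$, we get $b_i=0$ and $\rho(x,h_i)=0$. Also $\rho_{ij}$ has weight $\alpha_i-\alpha_j$. Thus $\rho_{ij}=0$ for $i\ne j$, and $y_i:=\rho_{ii}$ lies in $\mathfrak h$.

Replace $\omega$ by $\omega+\varepsilon\rho$. Then (2.4) holds with $H_i+\varepsilon y_i$ in place of $H_i$. Outside the Kac–Moody case, this finishes the proof.

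*Step 5: a generalized Cartan matrix does not move.* In the Kac–Moody case we must remove the $y_i$. Rescale $F_i$ so that $\alpha_i(y_i)=0$. Apply Lemma 4.1.1 with $\mathcal H'=M(c,\zeta)$; its hypothesis holds by Corollary 4.1.2 over $R/(\varepsilon)$. The resulting map $\lambda$ sends $r_{ii}$ to $y_i$ and kills the other relators.

Fix $j\ne i$, and put $b=1-a_{ij}$ and $v=(\operatorname{ad}e_i)^be_j\in\mathfrak k$. The element $\lambda(v)$ has weight $b\alpha_i+\alpha_j$, which is not a root, so $\lambda(v)=0$. Modulo the ideal generated by the other relators,
$$[f_i,v]\equiv-\sum_{l=0}^{b-1}(\operatorname{ad}e_i)^l(\operatorname{ad}r_{ii})(\operatorname{ad}e_i)^{b-1-l}e_j ,$$
because the terms containing $h_i$ have total coefficient $-b(a_{ij}+b-1)=0$. Applying $\lambda$ gives
$$b\,\alpha_j(y_i)\,(\operatorname{ad}e_i)^{b-1}e_j=0 .$$
Hence $\alpha_j(y_i)=0$, and $y_i\in\mathfrak z$. Choose a linear map $\nu:\mathfrak h\to\mathfrak z$ with $\nu(h_i)=y_i$, and add $\varepsilon\nu$ to the lift of $\mathfrak h$. Then (2.4) holds with $H_i=h_i$. Corollary 4.1.2 completes the proof. ∎

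### 4.3. The parameters are invariants

**Theorem 4.3.1.** *In the Kac–Moody case, the maps*
$$(c,\zeta)\mapsto M(c,\zeta)\quad(\dim\mathfrak g=\infty),\qquad(s,\zeta)\mapsto\widehat M(s,\zeta)$$
*are bijections onto the equivalence classes of deformations of $U$ and of $\widehat U$, respectively. Here $\zeta$ ranges over $\mathfrak m\otimes Z$. The parameters $c$ and $s$ range over $\mathfrak m$ if $A$ is symmetrizable, and are zero otherwise.*

*Proof.* Only injectivity remains, and we may assume that $R$ is Artinian. Each model has the following self-equivalences, all of which lift along surjections of base rings:

1. $\sigma=\operatorname{Ad}u$ and $J=(u\otimes u)^{-1}\Delta(u)$, for $u\equiv1\pmod{\mathfrak m}$;
2. $\sigma=\mathrm{id}$ and $J=\exp y$, for $y\in\mathfrak m\otimes\Lambda^2\mathfrak z$;
3. $J=1$, with $\sigma$ fixing $E_i,F_i$ and sending $x$ to $x+\nu(x)$, for $\nu\in\mathfrak m\otimes\operatorname{Hom}(\mathfrak h/\mathfrak h',\mathfrak z)$.

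Type 3 changes $\Omega$ by a central element, so it preserves the associator.

We prove by induction on the length of $R$ that equivalent models have equal parameters, and that every self-equivalence is a composite of these three types. By induction, the two sets of parameters differ by $\varepsilon(\gamma_i,s_1,\omega_1,B_1,\varphi_1)$. After composing with a lifted self-equivalence, we may assume that $J=1+\varepsilon y$ and that $\sigma(X)=X+\varepsilon\vartheta(X)$ on generators.

Comparing associators gives
$$\partial y=\tfrac{s_1}{24}[\Omega_{12},\Omega_{23}]+\varphi_1 .$$
By (2.1), $s_1$, $\varphi_1$ and $\partial y$ vanish. Using type 1, we may assume $y\in\mathsf L^2$.

Comparing coproducts gives $\theta_1(X)+X\cdot y=\partial\vartheta(X)$, where
$$\theta_1(x)=B_1(x),\qquad\theta_1(e_i)=\gamma_ih_i\wedge e_i,\qquad\theta_1(f_i)=\gamma_ih_i\wedge f_i .$$
Both sides vanish by symmetry, so $\vartheta(V)\subseteq\mathsf L^1$. Taking $X\in\mathfrak h$ shows that $B_1=0$ and that $y$ has weight zero. In the ordinary setting, Lemma 3.2.1 and (3.3) give $\gamma_i=0$; in the completed setting this holds by definition. So $y$ is invariant, lies in $\Lambda^2\mathfrak z$, and can be removed using type 2.

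Finally, comparing products gives $[x,\vartheta(x')]-[x',\vartheta(x)]=-\omega_1(x,x')$. The left side has no component of weight zero, so $\omega_1=0$. Then the cocycle extending $\vartheta$ kills all relators. By Lemma 3.3.3, $\sigma$ is a composite of types 1 and 3. ∎

### 4.4. Coassociativity is automatic

**Theorem 4.4.1.** *Let $\dim\mathfrak g=\infty$ and let $A$ be invertible. Let $\mathcal H$ be a flat deformation of the algebra $U(\mathfrak g)$, and let $\Delta:\mathcal H\to\mathcal H^{\otimes2}$ be any algebra map lifting $\Delta_0$. Then $(\mathcal H,J\Delta J^{-1},1)$ is a standard deformation for some $J\equiv1\pmod{\mathfrak m}$.*

*Proof.* We need a replacement for Step 1 of Theorem 4.2.1. The symmetrization map gives a decomposition of $\mathfrak g$-modules
$$U\otimes U=\partial U\oplus\Lambda^2\mathfrak g\oplus C,$$
where $C$ is a direct sum of copies of $\mathfrak g$, copies of $S^2\mathfrak g$, and direct summands of $\mathfrak g^{\otimes p}$ with $p\ge3$.

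The derivation of (4.1) did not use coassociativity. It shows that the $C$-component of $\theta$ kills all relators. If this component is a coboundary, a conjugation removes it. A change of lifts then removes the component in $\partial U$, and Steps 2–5 apply. So let $\theta$ be a homogeneous cocycle killing all relators, with values in one of the three kinds of module. Since $\mathfrak z=0$, we have $\theta(\mathfrak h)=0$ and $W_{ij}=0$.

For $\mathfrak g$, apply Lemma 3.3.3.

For $S^2\mathfrak g$, argue as in Proposition 3.3.1, with $y+y^{21}$ in place of $y-y^{21}$. We reach $\theta(e_i)=T_ie_i$ and $\theta(f_i)=T_i'f_i$. Then
$$0=W_{ij}=-\big(\alpha_j(T_i)+\alpha_i(T_j')\big)e_if_j+\delta_{ij}(T_i+T_i')h_i .$$
So $T_i'=-T_i$ and $\alpha_j(T_i)$ is symmetric. Thus $\theta$ is the coboundary of an element of $S^2\mathfrak h$.

For $\mathfrak g^{\otimes p}$ with $p\ge3$, put $N=\mathfrak g^{\otimes(p-1)}$. Each of the families $(e_i)$ and $(f_j)$ is jointly injective on $\mathfrak g$. By looking at extreme components, the same holds on all positive tensor powers. So Lemma 3.1.3 applies to every layer, and gives $\theta=\mathsf dy$ for a formal series $y=\sum_{m\ge m_0}y_m$. It remains to show that this series is finite.

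Let $N(m)\subset N$ be the smallest subspace with $y_m\in\mathfrak g_m\otimes N(m)$; it is finite-dimensional. For large $m$, layer $m$ of $\mathsf dy$ vanishes, so
$$e_iN(m)\subseteq N(m-1),\qquad f_jN(m-1)\subseteq N(m).$$
Hence, for large $m$, the space $N(m)$ is stable under all products $e_{i_1}\cdots e_{i_l}f_{j_1}\cdots f_{j_l}$.

For $0\ne v\in N=\mathfrak g\otimes\mathfrak g^{\otimes(p-2)}$, consider the largest height that occurs in its first factor. Some $f_j$ preserves this number, and some $e_i$ raises it by one. A non-zero $N(m)$ would therefore contain vectors for which it is arbitrarily large. So $N(m)=0$ for large $m$. ∎

## 5. Specialization and quantization: MpLbA's vs. FoMpQUEAs

### 5.1. Quantizations of a multiparameter Lie bialgebra

**5.1.1. Multiparameter data.** Let $R=\Bbbk[[\hbar]]$. Let $\mathfrak g$ be an infinite-dimensional symmetrizable Kac–Moody algebra with $\operatorname{cork}A\le1$. Choose $T_i^\pm\in\mathfrak h$ with
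$$T_i^++T_i^-=2d_ih_i,\qquad\alpha_j(T_i^+)=\alpha_i(T_j^-).$$
The associated MpLbA [GG, §3.2.3] is $\mathfrak g$ with cobracket
$$\delta(\mathfrak h)=0,\qquad\delta(e_i)=2T_i^+\wedge e_i,\qquad\delta(f_i)=2T_i^-\wedge f_i .$$
The choice $T_i^\pm=d_ih_i$ gives the standard cobracket $\delta_{\rm st}$. By (3.3), $\delta-\delta_{\rm st}$ is a toral coboundary. We call $\delta$ *non-resonant* if $T_i^++T_j^-\ne0$ for all $i\ne j$. The standard cobracket is non-resonant.

A FoMpQUEA [GG, Definition 4.2.2] has primitive Cartan elements, and generators of weights $\pm\alpha_i$ with $[E_i,F_j]=0$ for $i\neq j$ and
$$\Delta E_i=E_i\otimes1+e^{\hbar T_i^+}\otimes E_i,\qquad\Delta F_i=F_i\otimes e^{-\hbar T_i^-}+1\otimes F_i .$$
Here the $T_i^\pm$ may depend on $\hbar$. It quantizes the MpLbA obtained at $\hbar=0$ [GG, Theorem 6.1.4]. Every *toral twist* of $U_\hbar(\mathfrak g)$, meaning a twist by $\exp(\hbar y)$ with $y\in\Lambda^2\mathfrak h[[\hbar]]$, is a FoMpQUEA [GG, Theorem 5.1.4].

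**Lemma 5.1.2.** *Extend $\delta$ to a differential on $\Lambda^\bullet\mathfrak g$. Its first cohomology is $\mathfrak h$. If $\delta$ is non-resonant, its second cohomology is $\Lambda^2\mathfrak h$.*

*Proof.* Extend $\alpha_i\mapsto T_i^\pm$ additively to $\beta\mapsto T_\beta^\pm$. For $u\in\mathfrak n_\pm$ of weight $\pm\beta$, induction on the height gives
$$\delta(u)=2T_\beta^\pm\wedge u+\delta'(u),\qquad\delta'(u)\in\Lambda^2\mathfrak n_\pm .$$
The map $\delta'$ is the same as for $\delta_{\rm st}$. Up to a scalar, it is dual to the bracket of $\mathfrak n_\mp$ [EK, §2.2]. Our complex is therefore the direct sum, over $\beta$ and $\gamma$, of the tensor products
$$\big(\Lambda^\bullet\mathfrak h,\ 2(T_\beta^++T_\gamma^-)\wedge\cdot\,\big)\otimes\big((\Lambda^\bullet\mathfrak n_+)_\beta,\delta'\big)\otimes\big((\Lambda^\bullet\mathfrak n_-)_{-\gamma},\delta'\big).$$
The first factor is acyclic unless $T_\beta^++T_\gamma^-=0$.

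The Serre relations present $\mathfrak n_\pm$ [Ka, Theorem 9.11]. So the other factors have first cohomology only in the weights $\pm\alpha_i$, and second cohomology only in the weights $\pm((1-a_{ij})\alpha_i+\alpha_j)$. For these weights $\beta$, the number $\beta(T_\beta^\pm)$ equals $2d_i$ or $2(1-a_{ij})d_i+2d_j$, so $T_\beta^\pm\ne0$. In degrees at most two, this leaves only $(\beta,\gamma)=(0,0)$ and, in degree two, $(\beta,\gamma)=(\alpha_i,\alpha_j)$. Non-resonance excludes the latter. ∎

**Theorem 5.1.3.** *After a substitution $\hbar\mapsto\hbar+O(\hbar^2)$, every QUEA with semiclassical limit $(\mathfrak g,\delta)$ is isomorphic to a twist of $U_\hbar(\mathfrak g)$. All of them are isomorphic to FoMpQUEAs, up to such a substitution, if and only if $\delta$ is non-resonant.*

*Proof.* By Theorem 4.2.1, such a QUEA $\mathcal H$ is isomorphic to $M(c,0)^J$. Both associators are trivial, so $J$ satisfies
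$$(J\otimes1)(\Delta\otimes\mathrm{id})(J)=(1\otimes J)(\mathrm{id}\otimes\Delta)(J).\tag{5.1}$$
Write $c=c'\hbar+\cdots$ and $J=1+\hbar y+\cdots$. Then $\delta=c'\delta_{\rm st}-\mathsf d(y-y^{21})$. Lemma 3.2.1 and (3.3) give $y-y^{21}\in\Lambda^2\mathfrak h$ and $c'=1$. Taking $c$ as the new parameter proves the first claim.

*The non-resonant case.* A *gauge transformation* $J\mapsto(u\otimes u)J\Delta(u)^{-1}$ preserves the isomorphism class of the twist. If $J=1+\hbar^ky+\cdots$, then $\partial y=0$ by (5.1), and a gauge transformation with $u\equiv1\pmod{\hbar^k}$ puts $y$ in $\Lambda^2\mathfrak g$.

For $k=1$ we have seen that this $y$ is toral. Hence $\mathcal H\cong\mathcal K^J$, where $\mathcal K$ is a toral twist of $U_\hbar(\mathfrak g)$ with limit $\delta$, and $J=1+\hbar^k\tilde y$ with $k\geq2$. We show how to increase $k$. Let $\Delta$ be the coproduct of $\mathcal K$, and assume that $\tilde y$ reduces to $y\in\Lambda^2\mathfrak g$.

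Since $2k\ge k+2$, equation (5.1) is linear in $\tilde y$ modulo $\hbar^{k+2}$. Applying $\operatorname{Alt}$ to it gives
$$\operatorname{Alt}\big((\Delta\otimes\mathrm{id})\tilde y-(\mathrm{id}\otimes\Delta)\tilde y\big)\equiv0\pmod{\hbar^2}.$$
Under $\operatorname{Alt}$ we may replace $\Delta$ by $\frac12(\Delta-\Delta^{\rm op})$, so this says that $\delta(y)=0$. By Lemma 5.1.2, $y=y'+\frac12\delta(x)$ with $y'\in\Lambda^2\mathfrak h$ and $x\in\mathfrak g$.

Let $\tilde x$ lift $x$. The gauge transformation by $u=\exp(\hbar^{k-1}\tilde x)$ adds
$$\hbar^{k-1}(\tilde x\otimes1+1\otimes\tilde x-\Delta\tilde x)$$
to $J$, modulo $\hbar^{k+1}$. This subtracts $\frac12\delta(x)$ from the skew-symmetric part of $y$. Remove the symmetric part by a further gauge transformation, and absorb $\exp(\hbar^ky')$ into $\mathcal K$. Now $J\equiv1\pmod{\hbar^{k+1}}$. The process converges, so $\mathcal H$ is isomorphic to a toral twist of $U_\hbar(\mathfrak g)$.

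*The resonant case.* Suppose $T_i^+=-T_j^-$ with $i\ne j$. Then
$$2d_i=\alpha_i(T_i^+)=-\alpha_i(T_j^-)=-\alpha_j(T_i^+)=\alpha_j(T_j^-)=2d_j .$$
In the FoMpQUEA with these constant data, put $K=e^{\hbar T_i^+}$ and $q=e^{2\hbar d_i}$. We use an elementary twist of the kind found in [Fr]:
$$J=\exp_q(\hbar^2F_j\otimes E_i),\qquad\exp_q(z)=\sum_{l\geq0}\frac{z^l}{(l)_q!},\qquad(l)_q=1+q+\dots+q^{l-1}.$$
Put
$$a=\hbar^2F_j\otimes E_i\otimes1,\qquad b=\hbar^2F_j\otimes K\otimes E_i,\qquad a'=\hbar^2\,1\otimes F_j\otimes E_i .$$
Then $ba=qab$, $ba'=qa'b$ and $aa'=a'a$. By the $q$-binomial theorem, both sides of (5.1) equal $\exp_q(a)\exp_q(a')\exp_q(b)$. Since $J\equiv1\pmod{\hbar^2}$, the twist by $J$ is a quantization of $(\mathfrak g,\delta)$.

In any FoMpQUEA, every element of $\operatorname{Ker}\delta$ has a primitive lift. Indeed, $\operatorname{Ker}\delta$ is the Cartan subalgebra, by the proof of Lemma 5.1.2, which applies to all MpLbA's. We show that our twist lacks this property.

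Choose $x\in\mathfrak h$ with $(\alpha_i-\alpha_j)(x)=1$. If $x+\hbar w$ were primitive for $\Delta^J$, we would have
$$\Delta w-w\otimes1-1\otimes w\equiv\hbar\,F_j\otimes E_i\pmod{\hbar^2}.$$
Then $w$ would reduce to an element $\bar w\in\mathfrak g$ with $\delta(\bar w)=2f_j\wedge e_i$. This contradicts $\delta(\mathfrak g)\subseteq\Lambda^2\mathfrak b_++\Lambda^2\mathfrak b_-$. ∎

### 5.2. Final overview

For an infinite-dimensional Kac–Moody algebra with indecomposable matrix, the complete list of deformations up to equivalence is as follows. The parameter $\zeta\in\mathfrak m\otimes Z$ is absent in corank at most one.

| | $A$ symmetrizable | $A$ not symmetrizable |
|---|---|---|
| deformations of $U$ | $M(c,\zeta)$, $c\in\mathfrak m$ | $M(0,\zeta)$ |
| deformations of $\widehat U$ | $\widehat M(s,\zeta)$, $s\in\mathfrak m$ | $\widehat M(0,\zeta)$ |

Apart from the central terms, a formal quantum group of Kac–Moody type therefore has at most one parameter that cannot be removed by a twist. That parameter exists exactly when the Cartan matrix is symmetrizable.
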